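# Multiplicity Problems on Algebraic Series in Noncommuting Variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** Balaji, Clemente, Nosan, Shirmohammadi and Worrell proved that zeroness of an algebraic power series in commuting indeterminates reduces to DegSLP and lies in $\mathbf{coRP}^{\mathbf{PP}}$. We extend this theorem, with the same bound, to a class of systems with noncommuting letters. We require only that each term contain at most one variable that depends on two or more letters. The key step is that a nonzero series of this kind is nonzero on matrices of polynomial dimension. For linear systems we obtain a deterministic polynomial-time algorithm. Hence multiplicity equivalence of linear context-free grammars, and language equivalence of unambiguous linear grammars, are in $\mathbf P$. To our knowledge neither was known to be decidable. We also improve the bound for finiteness of a commutative algebraic series from $\mathbf{coNP}^{\mathbf{PP}}$ to $\mathbf{coRP}^{\mathbf{PP}}$.

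## I. Introduction

This paper concerns algebraic power series whose indeterminates need not commute. For example, the equation $y=a+b+aa+bb+aya+byb$ defines the sum of all nonempty palindromes over $\{a,b\}$. Systems of such equations are weighted context-free grammars. Testing their solutions for zeroness amounts to deciding multiplicity equivalence of grammars, a long-standing open problem.

Balaji et al. [1] study the case in which all indeterminates commute, which they call EqAlg. Their main theorem reduces EqAlg to DegSLP, the problem of bounding the degree of a polynomial given by a circuit. This places EqAlg in $\mathbf{coRP}^{\mathbf{PP}}$.

We allow noncommuting *letters* alongside the commuting indeterminates. A variable is *unary* if it depends on at most one letter. A system is *almost linear* if each term has at most one occurrence of a non-unary variable. Unary variables may be multiplied freely, on both sides of the non-unary one. Every instance of EqAlg is almost linear, since it has no letters.

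**Theorem 1.** *Zeroness for proper almost linear systems is polynomial-time equivalent to EqAlg. It therefore reduces to DegSLP and lies in $\mathbf{coRP}^{\mathbf{PP}}$.*

The reduction replaces letters by matrices. The difficulty is that matrices of any fixed dimension satisfy polynomial identities, so the dimension has to be bounded.

**Theorem 2.** *There is a polynomial $p$ such that a nonzero series defined by a proper almost linear system of size $N$ is nonzero on generic matrices of dimension $p(N)$.*

A system is *linear* if it has no commuting indeterminates and each term contains at most one variable. Here neither randomness nor an oracle is needed.

**Theorem 3.** *Zeroness for proper linear systems is in $\mathbf P$. If the series is nonzero, then some word of polynomial length has a nonzero coefficient.*

The problem FinAlg asks whether a commutative algebraic series has finite support. It is placed in $\mathbf{coNP}^{\mathbf{PP}}$ in [1].

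**Theorem 4.** *FinAlg lies in $\mathbf{coRP}^{\mathbf{PP}}$ and is $\mathbf{coNP}$-hard.*

For grammars we obtain the following.

**Corollary 5.**

1. *Multiplicity equivalence of linear context-free grammars is in $\mathbf P$. So is language equivalence of unambiguous linear grammars.*
2. *Multiplicity equivalence is in $\mathbf{coRP}^{\mathbf{PP}}$ for grammars in which each right-hand side has at most one occurrence of a nonterminal generating a non-unary language.*

We do not lower the bound for EqAlg itself, and we do not settle multiplicity equivalence for all grammars. Proposition 12 gives a barrier to the first goal, and Section VI discusses the second.

### A. Related Work

The closest result on linear grammars assumes a special symbol marking the centre of each word (see [1, Sec. V]). Such grammars are two-tape automata, whose multiplicity equivalence Harju and Karhumäki decided by linear algebra over a skew field [6]. Worrell gave a proof using generic matrices [15]. Without a marker, derivations with different centres can cancel, and the reduction to two tapes fails. Raz [11] treats special cases of multiplicity equivalence. Language equivalence is decidable for deterministic pushdown automata [14], [12]. Makarov [9] discusses matrix substitution for unambiguous grammars and identifies a computable dimension bound as the missing step.

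We borrow two ideas. One is the greedy construction of a basis of reachable states, as in [13], [6]. The other is to combine divisibility of ranks with the deletion of a row and a column, as in work on noncommutative rank [4], [7]. Our contribution is to treat the unknown series as a linear functional on a finite-dimensional state space, and to show by a contraction argument that rank conditions force this functional to vanish.

## II. Background

### A. Power Series and Equation Systems

Let $X$ be a tuple of central indeterminates, $\Sigma$ an alphabet of $n$ letters, and $Y$ a tuple of variables. A *system* consists of equations $y_i=P_i$. Each $P_i$ is a sum of *terms* $\gamma u$, where $\gamma$ is an integer multiple of a monomial in $X$, written in binary, and $u$ is a word over $\Sigma\cup Y$.

The system is *proper* if $\gamma$ has no constant term whenever $u$ is empty or a single variable. Fixed-point iteration then gives a unique solution in $\mathbb Z[[X]]\langle\!\langle\Sigma\rangle\!\rangle$ with zero constant terms. The system *defines* the first component of this solution. For $\Sigma=\emptyset$, zeroness of this component is EqAlg. (Binary exponents on variables, allowed in [1], are removed by repeated squaring.)

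A variable is *unary* if the equations reachable from it mention at most one letter. Its value then lies in $\mathbb Z[[X]][[a]]$ for some letter $a$.

### B. Generic Matrices

Let $F$ be a field of characteristic zero. Put $O=F[[\tau]]$ and $R=O\langle\!\langle\Sigma\rangle\!\rangle$, where $\tau$ is an auxiliary central parameter.

For $D\ge1$, let $G_a$ ($a\in\Sigma$) be $D\times D$ matrices of distinct commuting indeterminates, and let $K_D$ be the fraction field of $O[[G]]$. For a matrix $P$ over $R$, write $P^{(D)}$ for the block matrix obtained by substituting $G_a$ for $a$.

A series $f$ *vanishes in dimension $D$* if $f^{(D)}=0$. It then vanishes in all smaller dimensions. A series that vanishes in every dimension is zero, because matrices of dimension $k+1$ can isolate any word of length $k$.

**Lemma 6.** *The number $\operatorname{rk}_D P:=\frac1D\operatorname{rank}_{K_D}P^{(D)}$ is an integer.*

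*Proof.* By Amitsur's theorem [2], every nonzero element of the algebra generated by generic matrices over a field has nonzero determinant. Passing to lowest homogeneous parts, the same holds for the image of $R$ in $M_D(K_D)$. This image is thus a domain satisfying a polynomial identity, and hence an Ore domain [2]. Its skew field of fractions embeds in $M_D(K_D)$. Gaussian elimination over that skew field gives the claim. ∎

## III. A Dimension Bound

In this section we prove Theorem 2. If the first variable is unary then dimension one suffices, so assume it is not.

### A. A Normal Form

Call a series *affine* if it lies in $O+\sum_{a\in\Sigma} aO[[a]]$. Call a matrix affine if all its entries are.

**Lemma 7.** *Let $F$ be the fraction field of $\mathbb Z[[X]]$. The series defined by a proper almost linear system of size $N$ is the first entry of a row vector $A\in F\langle\!\langle\Sigma\rangle\!\rangle^s$, with $s=O(N)$, that satisfies*
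$$A=c+\sum_{a\in\Sigma}\sum_{k\ge1}a^kA\,N_{a,k}+AV. \tag{1}$$
*Here $c$ and the $N_{a,k}$ have entries in $F$, and $V$ is an affine matrix over $F$ with zero constant term.*

*Proof.* Keep the non-unary variables as unknowns and replace the unary variables by their values. Add an unknown $y_0$ with equation $y_0=1$, and append it to every term that has no unknown.

Each term now has the form $\gamma\,\alpha_1\cdots\alpha_p\,y\,\beta_1\cdots\beta_q$. Every $\alpha_i$ and $\beta_i$ involves at most one letter and has zero constant term. Using a fresh unknown for each factor, we may assume that each term is $\gamma\alpha y$, $\gamma y\beta$ or $\gamma y$. By properness, the last form occurs only when $\gamma$ has no constant term.

Separating the letter-free parts of the coefficients gives (1) with an extra summand $AN_0$. The entries of $N_0$ lie in the ideal generated by $X$, so $I-N_0$ is invertible. Move $AN_0$ to the left-hand side and multiply on the right by $(I-N_0)^{-1}$. ∎

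### B. Stabilisation of Ranks

A matrix $P$ over $R$ has *cost at most $t$* if
$$P=\Lambda L^{-1}\mu,$$
where $L$ is an affine $t\times t$ matrix whose constant term is invertible over $O$, $\Lambda$ is affine, and $\mu$ has entries in $O$.

For a letter $a$ and $z\in\tau O$, define a continuous $O$-linear map $\theta_{a,z}:R\to R$ by
$$\theta_{a,z}(a^ku)=z^ku\qquad(k\ge0,\ u\text{ a word not beginning with }a).$$
Put $\delta_{a,z}=\theta_{a,z}-\theta_{a,0}$.

**Lemma 8.** *Let $P,P'$ have costs at most $t,t'$. Then $P+P'$, $PP'$ and $[P\mid P']$, when defined, have cost at most $t+t'$. Applying $\theta_{a,z}$ or $\delta_{a,z}$, or multiplying by a matrix over $O$, does not increase cost.*

*Proof.* For sums and juxtaposition use $\operatorname{diag}(L,L')$. For products use $\begin{pmatrix}L&-\mu\Lambda'\\0&L'\end{pmatrix}$. Multiplication by a matrix over $O$ is absorbed into $\Lambda$ or $\mu$.

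For $\theta_{a,z}$, normalise so that $L=I-\sum_bW_b$, with $W_b$ over $bO[[b]]$. Write $\Lambda=\Lambda_a+\Lambda'$, where $\Lambda_a$ is over $O[[a]]$ and $\Lambda'$ is over $\sum_{b\ne a}bO[[b]]$. No word occurring in
$$(I-W_a)L^{-1}=I+\sum_{b\ne a}W_bL^{-1}$$
begins with $a$. Hence
$$\theta_{a,z}P=\Big(\Lambda_a(z)\,(I-W_a(z))^{-1}(I-W_a)+\Lambda'\Big)L^{-1}\mu .$$
The first factor is affine, and $L,\mu$ do not depend on $z$. This also covers $\delta_{a,z}$. ∎

**Lemma 9.** *Let $P$ be a $p\times q$ matrix of cost at most $t$, and put $T=t+\max(p,q)$. Then $\operatorname{rk}_DP$ is the same for all $D>(n+3)T$.*

*Proof.* Consider the affine matrix
$$\widehat P=\begin{pmatrix}L&\mu\\ \Lambda&0\end{pmatrix}.$$
Taking a Schur complement gives $r_D:=\operatorname{rk}_D\widehat P=t+\operatorname{rk}_DP$. Also $r_D\le T$.

Ranks are unchanged if we substitute $C_aZ_aC_a^{-1}$ for $G_a$, where $C_a$ is generic and $Z_a$ is a diagonal matrix of fresh power series variables. Indeed, this substitution preserves degree in the series variables, and it is injective because diagonalisable matrices are Zariski dense.

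Make this substitution in dimension $D+1$. Fix a letter and drop its subscript. Let $C',Z'$ be the upper left $D\times D$ corners of $C,Z$. Let $v$ consist of the first $D$ entries of the last row of $C$, and let $r$ be the last column of $C^{-1}$. Multiplying by $C$ verifies that
$$C^{-1}\begin{pmatrix}I\\0\end{pmatrix}=\begin{pmatrix}C'^{-1}\\0\end{pmatrix}-r\,(vC'^{-1}).$$
So for every one-letter series $\alpha$, the corner of $C\alpha(Z)C^{-1}$ equals
$$C'\alpha(Z')C'^{-1}+(\text{a column})\cdot vC'^{-1}.$$
The row $vC'^{-1}$ does not depend on $\alpha$.

Now delete the last row and column of every block of the evaluated matrix $\widehat P$. This changes its rank by at most $2T$. By the last display, the result differs from a generic evaluation in dimension $D$ by a matrix of rank at most $T$ for each letter. Therefore
$$|(D+1)r_{D+1}-Dr_D|\le(n+2)T,$$
and so $D\,|r_{D+1}-r_D|\le(n+3)T$. Since both ranks are integers, the lemma follows. ∎

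### C. Removing the First Block of a Word

For $k\ge1$, let $\partial_{a,k}f$ be the sum of $f(a^ku)\,u$ over all words $u$ not beginning with $a$. Then
$$\delta_{a,z}f=\sum_{k\ge1}z^k\,\partial_{a,k}f,\qquad f=f(\varepsilon)+\sum_{a}\sum_{k\ge1}a^k\,\partial_{a,k}f. \tag{2}$$

**Lemma 10.** *If $f$ vanishes in dimension $D+1$, then $f(\varepsilon)=0$ and $\delta_{a,z}f$ vanishes in dimension $D$.*

*Proof.* The first claim is clear. For the second, let $v$ be a unit row vector and substitute
$$a\mapsto\begin{pmatrix}z&0\\0&G_a\end{pmatrix},\qquad b\mapsto\begin{pmatrix}0&vG_b\\0&G_b\end{pmatrix}\quad(b\ne a).$$
Write $\theta_{a,z}f=f_0+f_1$, where $f_0$ is the constant term. The first row of the value of $f$ is $(f_0,\ vf_1^{(D)})$. As $v$ is arbitrary, $\theta_{a,z}f$ vanishes in dimension $D$. The same holds with $z=0$. ∎

We next show that these operators act linearly on a finite vector of coefficients. Put
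$$\tilde c=c(I-V)^{-1},\qquad B_a=\sum_{k\ge1}a^kA\,N_{a,k}(I-V)^{-1}.$$
By (1), $A=\tilde c+\sum_aB_a$. Every word occurring in $B_a$ begins with $a$. Let $B=(B_a)_{a\in\Sigma}$, a row vector of length $m=ns$.

Let $N_a(z)=\sum_kN_{a,k}z^k$ and $H_a(z)=N_a(z)(I-V)^{-1}$. Define
$$Q_a(z)=\sum_{k\ge1}Q_{a,k}z^k:=\sum_{j\ge1}H_a(z)^j=N_a(z)\,(I-N_a(z)-V)^{-1}.$$
Substituting $A=\tilde c+\sum_bB_b$ repeatedly into the definition of $B_a$ gives
$$B_a=\sum_{k\ge1}a^k\Big(\tilde c+\sum_{b\ne a}B_b\Big)Q_{a,k}. \tag{3}$$
Let $M_a(z)=\sum_kM_{a,k}z^k$ be the $m\times m$ block matrix whose $(b,a)$ block is $Q_a(z)$ for each $b\ne a$, and whose other blocks are zero. For $z\in\tau O$, each of $\tilde c$, $Q_a(z)$ and $M_a(z)$ has cost at most $s$.

**Lemma 11.** *For a column $\rho=(\rho_b)_{b\in\Sigma}\in R^m$ and $e\in R$,*
$$\delta_{a,z}(B\rho+e)=B\,M_a(z)\rho+\big(\delta_{a,z}e+\theta_{a,z}(\tilde c\,Q_a(z)\rho_a)\big).$$

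*Proof.* For $b\ne a$, the map $\theta_{a,z}$ fixes every right multiple of an entry of $B_b$. So $\delta_{a,z}(B_b\rho_b)=0$. Also $\theta_{a,z}(a^kf)=z^k\theta_{a,z}f$. Thus (3) gives
$$\theta_{a,z}(B_a\rho_a)=\sum_{b\ne a}B_bQ_a(z)\rho_a+\theta_{a,z}(\tilde c\,Q_a(z)\rho_a),$$
and this is zero when $z=0$. ∎

### D. Proof of Theorem 2

Put $g=A_1$, and let $\Gamma$ be the set of pairs $(a,\tau^j)$ with $a\in\Sigma$ and $j\ge1$. For $w\in\Gamma^*$, define $g_w$ by $g_\varepsilon=g$ and $g_{w(a,z)}=\delta_{a,z}g_w$. Lemma 11 gives
$$g_w=B\rho_w+e_w,\qquad \rho_{w(a,z)}=M_a(z)\rho_w .$$
Here $\rho_\varepsilon$ consists of $n$ copies of the first unit vector, and $e_\varepsilon=\tilde c_1$.

By Lemma 8, each step increases the cost of $\rho_w$ by at most $s$. It increases the cost of $e_w$ by at most $2s$ plus the cost of $\rho_w$. So for $|w|\le m$ the column $\binom{\rho_w}{e_w}$ has cost at most $3s(m+1)^2$. Set
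$$d_1=4(n+3)s(m+1)^3+1,\qquad d=d_1+m .$$
Consider a matrix made of at most $m+1$ such columns, with or without its last row. By Lemma 9, it has the same $\operatorname{rk}_D$ for all $D\ge d_1$.

Suppose that $g$ vanishes in dimension $d$. By Lemma 10, for $|w|\le m$ the series $g_w$ vanishes in dimension $d_1$ and has zero constant term. Fix $D\ge d_1$ and write $K=K_D$. We show that $g^{(D)}=0$, which suffices. Below, series are evaluated in dimension $D$ unless stated otherwise.

**Step 1: a linear functional.** Start with $S=\{\varepsilon\}$. While there are $w\in S$ and $\gamma\in\Gamma$ such that the columns of $\rho_{w\gamma}$ enlarge the span of the columns of $(\rho_u)_{u\in S}$, add $w\gamma$ to $S$.

By Lemma 6, each addition increases the dimension by exactly $D$. So $|S|\le m$, the words in $S$ have length less than $m$, and the chosen columns form a basis of a subspace $W\subseteq K^{mD}$. Define a linear map $\varphi:W\to K^D$ by
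$$\varphi(\rho_wv)=g_wv\qquad(w\in S,\ v\in K^D).$$

We claim that this formula also holds with $w\gamma$ in place of $w$, for all $w\in S$ and $\gamma\in\Gamma$. Let $P$ have columns $\rho_u$ for $u\in S\cup\{w\gamma\}$. Let $P^+$ be $P$ with the extra row $(e_u)_u$.

In dimension $d_1$ that row equals $-BP$, so $\operatorname{rk}_{d_1}P^+=\operatorname{rk}_{d_1}P$. By stabilisation, $\operatorname{rk}_DP^+=\operatorname{rk}_DP$. Hence in dimension $D$ the kernel of $P$ is annihilated by $(e_u)_u$, and so also by $(g_u)_u=BP+(e_u)_u$. Since the columns of $\rho_{w\gamma}$ lie in $W$, the claim follows.

**Step 2: a homogeneous equation.** Fix $w\in S$, a letter $a$ and a unit vector $v$. Put
$$\eta_k=\big(M_{a,k}\rho_wv,\ (\partial_{a,k}g_w)v\big).$$
These vectors have entries in $O[[G]]$. By Step 1 and (2), the graph of $\varphi$ contains $\sum_k\tau^{jk}\eta_k$ for every $j\ge1$.

It follows that the graph contains each $\eta_k$. To see this, let $\ell$ be a linear form that vanishes on the graph, with denominators cleared. Then $\sum_k\tau^{jk}\ell(\eta_k)=0$ for all $j$. The first nonzero $\ell(\eta_k)$ would be divisible by every power of $\tau$, which is impossible.

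Thus each $M_{a,k}$ maps $W$ into itself, and $\varphi(M_{a,k}\rho_wv)=(\partial_{a,k}g_w)v$. Since $g_w$ has zero constant term, (2) gives
$$\varphi(\xi)=\sum_{a}\sum_{k\ge1}G_a^k\,\varphi(M_{a,k}\xi) \tag{4}$$
for every vector $\xi$ in our basis of $W$.

**Step 3: contraction.** Let $\nu$ be the valuation on $K$ given by the lowest total degree in the entries of the $G_a$. Extend it to vectors by taking minima. Suppose $\varphi\ne0$. Since $\varphi$ is the restriction of a matrix over $K$, there is a largest integer $\kappa$ such that
$$\nu(\varphi(\xi))\ge\kappa+\nu(\xi)\qquad\text{for all }\xi\in W.$$
The entries of $M_{a,k}$ have nonnegative valuation. So the terms of (4) with index $k$ have valuation at least $k+\kappa+\nu(\xi)$. The sum therefore converges in the completion of $K$, and by linearity (4) holds throughout $W$.

But then $\nu(\varphi(\xi))\ge1+\kappa+\nu(\xi)$ for all $\xi\in W$, contradicting the choice of $\kappa$. Hence $\varphi=0$, and in particular $g^{(D)}=0$. This proves Theorem 2 with $d=O(n^4s^4)$. ∎

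## IV. Complexity of Zeroness and Finiteness

### A. Almost Linear Systems

*Proof of Theorem 1.* EqAlg is the case $\Sigma=\emptyset$. For the converse reduction, compute $d$ from Theorem 2. Use fresh variables to split each term into products of two factors, which preserves properness. Replace every letter by a generic $d\times d$ matrix, and every variable by a $d\times d$ matrix of variables. Reading the equations entrywise gives a proper commutative system of polynomial size.

Add an output variable with equation $y=\sum_{i,j}t_{ij}(y_1)_{ij}$, where the $t_{ij}$ are fresh indeterminates. Its value is zero exactly when the original series vanishes in dimension $d$. By Theorem 2, this holds exactly when that series is zero. The remaining assertions follow from [1, Theorem 2]. ∎

### B. Linear Systems

We use the following result [5], [7]. Given a matrix of affine linear forms over $\mathbb Q$, its noncommutative rank, which is the eventual value of $\operatorname{rk}_D$, can be computed in deterministic polynomial time.

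*Proof of Theorem 3.* Carry out the construction of Lemma 7, keeping all variables as unknowns. In polynomial time this gives (1) with integer coefficients, with $V$ linear and $N_{a,k}=0$ for $k>1$. Put $M_a=N_{a,1}(I-V)^{-1}$, so that $A=\tilde c+\sum_aaAM_a$. The ordinary left quotient by a letter satisfies
$$a^{-1}(A\rho+e)=AM_a\rho+a^{-1}(\tilde c\rho+e).$$
Start with $\rho_\varepsilon$ the first unit vector and $e_\varepsilon=0$. For each $w\in\Sigma^*$ we obtain $g_w:=w^{-1}A_1=A\rho_w+e_w$, with $\rho_{wa}=M_a\rho_w$.

For $|w|\le s$, we can compute representations of $\rho_w$ and $e_w$ by affine linear matrices in polynomial time. Indeed, $\rho_w$ and $\tilde c\rho_w$ are products of $O(s)$ given matrices, and $e_w$ is a sum of at most $s$ iterated quotients of such products. If $L=I-\sum_aaW_a$ and $\Lambda=\Lambda_0+\sum_aa\Lambda_a$, then a quotient just replaces $\Lambda$ by $\Lambda_a+\Lambda_0W_a$.

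Using $\widehat P$ from Lemma 9, we can therefore compute the eventual rank of any matrix formed from these columns. Construct $S\subseteq\Sigma^*$ greedily as in Step 1, using eventual ranks. Accept if and only if both of the following hold:

1. For each $w\in S$, the constant term of $g_w$, which equals that of $\tilde c\rho_w+e_w$, is zero.
2. For each $w\in S$ and $a\in\Sigma$, adding the row $(e_u)_u$ to $(\rho_u)_{u\in S\cup\{wa\}}$ does not increase its eventual rank.

If $A_1=0$, then $e_u=-A\rho_u$ for every $u$, so both tests pass. Conversely, suppose they pass, and fix any sufficiently large $D$. Define $\varphi$ as in Step 1. The second test gives $\varphi(M_a\rho_wv)=g_{wa}v$ for $w\in S$. The first then gives $\varphi(\xi)=\sum_aG_a\varphi(M_a\xi)$ on $W$. Step 3 yields $\varphi=0$, so $A_1=0$.

Finally, in dimension $d$, equation (1) is a linear system in $sd^2$ unknowns. By Cramer's rule, each entry of $A_1^{(d)}$ is a fraction whose numerator has degree less than $sd^2$ and whose denominator has constant term $1$. By Theorem 2, a nonzero $A_1$ therefore has a nonzero coefficient at a word of length less than $sd^2$. ∎

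### C. Finiteness

We use two facts from [1, Secs. III-D and IV-C]. Given a proper commutative system defining $A=\sum a_{\mathbf v}X^{\mathbf v}$, one can compute in polynomial time:

- an integer $E$, in binary, such that $A$ has finite support if and only if $a_{\mathbf v}=0$ whenever $E<|\mathbf v|\le M:=E^2+E$;
- a circuit for a polynomial $\tilde a$ that agrees with $A$ up to degree $M$.

We also use that a specified coefficient of a circuit can be computed modulo a given prime in $\mathbf{FP}^{\#\mathbf P}$ [8].

*Proof of Theorem 4.* We follow the randomisation that Kayal and Saha [8] use for DegSLP. Choose $r_1,\dots,r_k$ uniformly from $\{1,\dots,4M\}$. The coefficient of $x^M$ in
$$\tilde a(r_1x,\dots,r_kx)\,(1+x+\dots+x^{M-E-1})$$
is $J=\sum_{E<|\mathbf v|\le M}a_{\mathbf v}\mathbf r^{\mathbf v}$. The displayed polynomial has a circuit of polynomial size.

If $A$ has finite support, then $J=0$. Otherwise $J\ne0$ with probability at least $3/4$, by the Schwartz–Zippel lemma. As $J$ has at most exponentially many bits, a random prime of suitable polynomial length divides a nonzero $J$ with probability at most $1/4$. Accept if $J$ is zero modulo that prime.

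For hardness, it is $\mathbf{coNP}$-hard to decide whether $x^N-1$ divides a product $f_1\cdots f_t$ of sparse integer polynomials [10]. The proper system
$$y=xz_1\cdots z_t+x^Ny,\qquad z_i=xf_i$$
defines $x^{t+1}f_1\cdots f_t/(1-x^N)$. This series has finite support exactly when the divisibility holds. ∎

### D. A Barrier for the Commutative Problem

It is asked in [1] whether EqAlg reduces to polynomial identity testing. The standard identity test only evaluates its input in small finite rings. We show that such access does not suffice for EqAlg. This is a statement about black-box algorithms, and not a complexity lower bound for EqAlg.

Let $f\in\mathbb Z[x]$ have degree at most $N$ and coefficients of at most $N$ bits, with $f(0)\in\{0,-1\}$. Put $h=f+f^2$ and $p=x^Nf$, and consider the proper system
$$y=x^Nw-p,\qquad w=h-w^2 .$$
Its solution has $w=f$ if $f(0)=0$, and $w=-1-f$ otherwise. So $y=0$ if and only if $f(0)=0$.

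**Proposition 12.** *Let $q$ be large and $N\ge2q^2$. No randomised algorithm decides whether $y=0$ with error at most $1/3$ using only $q$ evaluations of $h$ and $p$ in commutative rings of size at most $2^q$.*

*Proof.* Take $f=f(0)+xr$, where $r$ has $N$ independent coefficients uniform in $[0,2^N)$. Fix the algorithm's coins and a transcript of queries and answers. Whether this transcript occurs depends only on the images of $h$ and $p$ in a quotient $\mathcal R$ of $\mathbb Z[x]$ with at most $2^{q^2}$ elements.

The powers $1,x,\dots,x^{N-1}$ span $\mathcal R$ additively. So the image of $r$ is uniform in $\mathcal R$, up to a factor $(1\pm2^{-N/2})^N=1\pm o(1)$.

Write $\mathcal R=\mathcal R_0\times\mathcal R_1$, where $x^N=0$ in $\mathcal R_0$ and $x$ is a unit in $\mathcal R_1$. Up to the same factor, $f$ is uniform on $(f(0)+x\mathcal R_0)\times\mathcal R_1$. The bijection $(f_0,f_1)\mapsto(-1-f_0,f_1)$ exchanges the two sets corresponding to $f(0)=0$ and $f(0)=-1$, and it preserves $h$ and $p$. Every transcript thus has the same probability in both cases, up to a factor $1\pm o(1)$. ∎

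## V. Applications to Context-Free Grammars

As in [1], grammars are proper: no right-hand side is empty or a single nonterminal. Reading the rules as equations gives a proper system over $\Sigma$. The coefficient of a word in its solution is the number of leftmost derivations of that word.

*Proof of Corollary 5.* Delete unproductive nonterminals. A nonterminal whose language lies in some $a^*$ then becomes a unary variable. Given start symbols with equations $y_1=P_1$ and $y_2=P_2$, add the output equation $y=P_1-P_2$. The resulting system is proper, and it defines zero exactly when all multiplicities agree.

The system is linear in case 1 and almost linear in case 2, so Theorems 3 and 1 apply. For unambiguous grammars all multiplicities are $0$ or $1$, and multiplicity equivalence coincides with language equivalence. ∎

For example, case 2 covers the grammar
$$S\to aSa\mid bSb\mid CSE\mid ab,\qquad C\to a\mid CC,\qquad E\to b\mid EE .$$
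It is not linear, and its language is not bounded.

## VI. Discussion

The natural goal is Theorem 2 for all proper systems. It would place multiplicity equivalence of arbitrary context-free grammars in $\mathbf{coRP}^{\mathbf{PP}}$. It would also give a polynomial dimension bound for noncommutative circuits of exponential degree, a question going back to Bogdanov and Wee [3].

We have not proved this, even for sums of products of two linear series. In that case the entries of $\rho_w$ are themselves solutions of linear systems. Deleting a row and a column from the input matrices need not change their values by a matrix of small rank, so the proof of Lemma 9 does not apply. Whether EqAlg reduces to polynomial identity testing also remains open, although Proposition 12 rules out algorithms that use only evaluation.
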